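\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathscr B}
\newcommand{\Res}{\mathcal R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{On the Growth of the Drag on a Body of Revolution\\ in Steady Navier--Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical a priori estimate of Leray and Hopf bounds the drag on a bluff body in steady Navier--Stokes flow by an exponential of the Reynolds number $\lambda$. We prove a polynomial bound for axisymmetric flow. Precisely, for $\lambda\ge1$, every axisymmetric flow with finite Dirichlet integral past a sphere, or past any body of revolution meeting its axis, has drag coefficient at most $C\lambda^5$, with $C$ independent of the shape. This follows from an inequality valid for all steady flows past such a body, symmetric or not. We also bound the velocity field, and the terminal speed of a falling sphere.
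\end{abstract}

\section*{Introduction}
How large can the force exerted by a viscous stream on an obstacle be? Experiments show that the drag coefficient of a bluff body stays bounded as the Reynolds number $\lambda$ increases, and computations of the steady axisymmetric flow past a sphere point the same way \cite{Fo}. What has been deduced from the Navier--Stokes equations is much weaker. Steady flows with finite Dirichlet integral exist for every $\lambda$ \cite{Le}, and they are estimated by means of the solenoidal extension of the boundary data due to Leray and Hopf \cite{Ho}, \cite[Chapters IX and X]{Ga}. This extension must be supported in a layer of thickness $e^{-c\lambda}$, so that the resulting bound for the dissipation and the drag is {\em exponential} in $\lambda$. The same growth appears in the maximum modulus estimate of Maz'ya and Rossmann for bounded domains \cite{MR}.

The situation is different when the walls move tangentially. In that case Hopf's idea, developed by Doering and Constantin into the background method \cite{DC,FAW}, gives bounds of the expected order. In this way Kumar and Garaud \cite{KG} bounded the drag coefficient of a flat plate aligned with the stream. A bluff body, however, moves normally to its own surface and is subject to a {\em pressure} drag. Tilgner \cite{Ti} bounds the dissipation around a sphere in terms of the amplitude of the velocity, which is itself unknown, while Vasseur and Yang \cite{VY} estimate the skin friction and leave the pressure drag aside. For axisymmetric flow, Korobkov, Pileckas and Russo \cite{KPR1,KPR2} obtain a priori bounds under very general conditions on the data, but they argue by contradiction and get no rate. As far as we know, it has remained open whether the drag on a sphere grows at most polynomially, even among steady axisymmetric flows.

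In this paper we answer this last question in the affirmative. In units in which density, viscosity and the size of the body equal one, we show that every steady axisymmetric flow $u$ past a body of revolution meeting its axis satisfies
\[
\|\nabla u\|_2\le C\lambda^4,\qquad \text{drag}\le C\lambda^7,\qquad \lambda\ge1,
\]
where $C$ is a numerical constant; see Theorem \ref{th:axi}, which also allows the body to spin. No assumption is made on separation, on the number or size of the eddies, or on uniqueness. The result is a special case of Theorem \ref{th:gen}, which holds for {\em every} steady flow past such a body and shows that faster growth can only be caused by the deviation of the flow from symmetry.

The proof rests on the choice of a test field. The drag can be computed with any solenoidal field that is constant near the body. Hopf constructs this field by cutting off at a small distance from the wall. We cut off instead at a small value of the {\em vector potential of the solution itself}. The large part of the test field is then parallel to the streamlines, and the inertial force does no work on it. As a consequence the drag is bounded by the power $7/4$ of the Dirichlet norm, rather than by its square, and the energy equality does the rest. The use of the stream function as a transversal variable goes back to von Mises \cite{vM}. Our estimate is also related to a qualitative fact used in \cite{Am,KPR1,KPR2}, namely, that a steady Euler flow of class $W^{1,2}$ vanishing on a connected wall has constant pressure there.

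Two questions are {\em not} settled here. We do not prove that the drag coefficient is bounded, and we do not expect the exponent $7$ to be optimal. Nor do we obtain an unconditional polynomial bound for flows without symmetry.

The paper is organized in three sections. Section 1 contains the weak formulation and some basic properties of its solutions. In Section 2 we construct the test field and estimate the force. The main results are proved in Section 3.

\section{The Problem and its Weak Formulation}
Let the body $\B$ be the closure of a bounded Lipschitz domain of $\R^3$, with connected exterior $\Omega$. We assume that $\B$ is invariant under rotations about the $x_1$-axis, that it meets this axis, and that it lies in the ball of radius $L$ centered at the origin. We measure lengths in units of $L$, velocities in units of $\nu/L$ and forces in units of $\rho\nu^2$, where $\rho$ and $\nu$ are the density and kinematic viscosity of the liquid. Thus $\B\subset\overline{B_1}$.\footnote{$B_R$ is the open ball of radius $R$ centered at the origin. We write $\|\cdot\|_{q,E}$ for the norm of $L^q(E)$, and omit $E$, also in integrals, when $E=\R^3$. Unless otherwise stated, $C$ denotes a positive numerical constant, independent of the body, of the parameters and of the solution.} Cylindrical coordinates are denoted by $(r,\theta,x_1)$, and we put
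\[
\sigma(x):=e_1\times x=r\,e_\theta .
\]
The steady flow past $\B$ is governed by
\begin{equation}\label{NS}
\begin{array}{c}
\Delta u=u\cdot\nabla u+\nabla p,\qquad \Div u=0\quad\text{in }\Omega,\\[4pt]
u=\varpi\,\sigma\quad\text{on }\partial\Omega,\qquad \displaystyle\lim_{|x|\to\infty}u(x)=\lambda e_1 .
\end{array}
\end{equation}
Here $\lambda>0$ is the Reynolds number and $\varpi\in\R$ is the spin of the body. The case of main interest is $\varpi=0$. We always extend $u$ to $\B$ by $\varpi\sigma$.

Let $\mathcal H$ be the homogeneous Sobolev space of solenoidal fields $v\in L^6(\R^3)$ with $\nabla v\in L^2(\R^3)$, so that $\|v\|_6\le C\|\nabla v\|_2$ for $v\in\mathcal H$. For $\varphi\in W^{1,2}(\R^3)$ of compact support, set
\[
\Res(\varphi):=\int\big(u\otimes u:\nabla\varphi-\nabla u:\nabla\varphi\big).
\]
We call $u$ a {\em Leray solution} of \eqref{NS} if $u-\lambda e_1\in\mathcal H$, $u=\varpi\sigma$ in $\B$, and $\Res(\varphi)=0$ for all solenoidal $\varphi\in C_0^\infty(\Omega)$. It is {\em axisymmetric} if its cylindrical components do not depend on $\theta$. Axisymmetric Leray solutions exist for all $\lambda$ and $\varpi$, since Leray's construction can be carried out in the class of such fields.

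Fix once and for all a radial function $\zeta\in C_0^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{3/2}$. The solenoidal fields $b_1:=\frac12\curl(\zeta\sigma)$ and $b_2:=\zeta\sigma$ coincide near $\B$ with $e_1$ and $\sigma$, respectively. The {\em drag} and the {\em torque} are
\[
F:=\Res(b_1),\qquad T:=\Res(b_2).
\]
If the boundary is smooth, an integration by parts shows that these are the $e_1$-components of the force and of the moment that the liquid exerts on $\B$. The drag coefficient, referred to the area $\pi L^2$, is $2F/(\pi\lambda^2)$. If $a\in W^{1,2}(\R^3)$ is solenoidal, has compact support and equals $e_1$ near $\B$, then $a-b_1$ has compact support in $\Omega$. By mollification we get
\begin{equation}\label{drag}
F=\Res(a)\qquad\text{for every such }a .
\end{equation}

We shall need the following known facts. The asymptotic estimate is due to Finn \cite{Fi} and Babenko \cite{Ba}; see \cite[Sections X.1, X.6 and X.8]{Ga}.

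\begin{lemma}\label{le:known}
Let $u$ be a Leray solution and $v:=u-\lambda e_1$. There is a pressure $p\in L^2(\Omega)$ such that
\begin{equation}\label{press}
\Res(\varphi)=-\int_\Omega p\,\Div\varphi
\end{equation}
for all $\varphi\in W^{1,2}_0(\Omega)$ of bounded support, extended by zero to $\B$. Moreover, for large $|x|$ and with a constant $c$ depending on the solution,
\[
|v(x)|\le c\,|x|^{-1}(1+|x|-x_1)^{-1}+c\,|x|^{-5/4}.
\]
\end{lemma}

Since $r^2\le2|x|(|x|-x_1)$, this estimate gives
\begin{equation}\label{decay}
v\in L^3(\R^3),\qquad \lim_{|x|\to\infty}r\,|v(x)|=0 .
\end{equation}
These two properties are used only qualitatively. The first one yields the classical energy equality, whose short proof we include.

\begin{lemma}\label{le:energy}
Every Leray solution satisfies $\|\nabla u\|_2^2=\lambda F-\varpi T$.
\end{lemma}

\begin{proof}
Let $\zeta_R:=\zeta(\cdot/R)$, $R\ge2$. The field $\zeta_Rv+\lambda b_1-\varpi b_2$ vanishes in $\B$ and is admissible in \eqref{press}. Integrating by parts in the convective term, we obtain
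\[
\int\zeta_R|\nabla u|^2-\lambda F+\varpi T
=\int_\Omega\Big(\tfrac12|v|^2u+p\,v-\tfrac12\nabla|v|^2\Big)\cdot\nabla\zeta_R .
\]
On $E_R:=B_{2R}\setminus B_R$ we have $|\nabla\zeta_R|\le C/R$ and $\|v\|_{2,E_R}\le CR^{1/2}\|v\|_{3,E_R}$. By \eqref{decay}, and because $p,\nabla v\in L^2(\Omega)$, the right-hand side tends to $0$ as $R\to\infty$.
\end{proof}

We now separate the symmetric part of the flow. Let $\mathcal G$ be the compact group of orthogonal maps of $\R^3$ that fix $e_1$, reflections included. For a vector field $f$ set $f^Q(x):=Q^\top f(Qx)$, and let $\Pi f$ be the average of $f^Q$ over $Q\in\mathcal G$. We call $f$ {\em invariant} if $\Pi f=f$, that is, if $f$ is axisymmetric and has no $\theta$-component. Given a Leray solution $u$, we define
\begin{equation}\label{not}
\begin{array}{c}
U:=\Pi u,\qquad w:=u-U,\\[4pt]
V:=\|\nabla u\|_2,\qquad W:=\|w\|_{4,B_2},\qquad A:=1+\lambda+V .
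\end{array}
\end{equation}
The operator $\Pi$ is an orthogonal projection in $\mathcal H$, and $\Pi e_1=e_1$, $\Pi\sigma=0$. Therefore $U$ is solenoidal, $U=0$ in $\B$, and
\begin{equation}\label{basic}
\|\nabla U\|_2\le V,\qquad \|U\|_{6,B_4}+\|u\|_{6,B_4}+W\le CA .
\end{equation}
If $a$ is invariant, then $\int\nabla w^Q:\nabla a$ and $\int(U\otimes w^Q+w^Q\otimes U):\nabla a$ do not depend on $Q$, by a change of variables. Since $\Pi w=0$, both integrals vanish. Hence, for invariant $a$,
\begin{equation}\label{split}
\Res(a)=\int U\otimes U:\nabla a-\int\nabla U:\nabla a+\int w\otimes w:\nabla a .
\end{equation}

In an axisymmetric flow $w$ reduces to the swirl, which is controlled by a well-known maximum principle.

\begin{lemma}\label{le:swirl}
If $u$ is an axisymmetric Leray solution, then $W^2\le|\varpi|\,V$. In particular, $w=0$ if $\varpi=0$.
\end{lemma}

\begin{proof}
Here $w=u_\theta e_\theta$. Let $\Gamma:=u\cdot\sigma=ru_\theta$, and for $k>|\varpi|$ put $f:=(\Gamma-k)^+$ and $g:=\frac12f^2+kf$, so that $\nabla g=\Gamma\nabla f$. The function $f$ does not depend on $\theta$, vanishes in $\B$, and has bounded support by \eqref{decay}. Thus $f\sigma$ is solenoidal, and $\Res(f\sigma)=0$ by \eqref{press}. Since $\nabla\sigma$ is constant and skew-symmetric,
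\[
\int u\otimes u:\nabla(f\sigma)=\int u\cdot\nabla g=0,
\]
while
\[
\int\nabla u:\nabla(f\sigma)=\int\nabla\Gamma\cdot\nabla f-2\int u\cdot(e_1\times\nabla f)
=\|\nabla f\|_2^2-2\int\frac{\partial_rg}{r}.
\]
The last integral equals $2\pi\iint\partial_rg\,dr\,dx_1$, which is nonpositive because $g\ge0$ has bounded support. Therefore $f=0$. The same argument applies to $-\Gamma$, and so $|ru_\theta|\le|\varpi|$. Finally, $\partial_\theta u=e_1\times u$ implies $|u_\theta|/r\le|\nabla u|$, whence $\int u_\theta^4\le\varpi^2V^2$.
\end{proof}

\section{Auxiliary Estimates}
Throughout this section $u$ is an arbitrary Leray solution, and we use the notation \eqref{not}. Our first step is to introduce a vector potential of $U$.

\begin{lemma}\label{le:pot}
There is a field $\Psi\in W^{2,2}(B_3)\subset C(\overline{B_3})$, with $|\Psi|$ independent of $\theta$, such that
\begin{equation}\label{pot1}
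\curl\Psi=U,\qquad \Psi=0\ \text{ in }\B,\qquad \|\Psi\|_{W^{2,2}(B_3)}\le CA,
\end{equation}
and
\begin{equation}\label{pot2}
U\cdot\nabla|\Psi|^2=-2\,\frac{U_r}{r}\,|\Psi|^2\quad\text{a.e. in }B_3 .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
\Psi(x):=\sigma(x)\int_0^1s\,U_1(x_1,sx_2,sx_3)\,ds,\qquad \psi:=\Psi\cdot\sigma .
\]
Then $\psi=\int_0^rt\,U_1(t,x_1)\,dt$ is the Stokes stream function, and $\Psi=\psi\,\sigma/r^2$. The map $x\mapsto(x_1,sx_2,sx_3)$ sends $B_4$ into itself and has Jacobian $s^2$. So Minkowski's inequality gives
\begin{equation}\label{mink}
\|\Psi\|_{6,B_4}\le4\,\|U\|_{6,B_4}\int_0^1s^{2/3}\,ds .
\end{equation}
If $U$ is smooth, the condition $\Div U=0$ gives $\partial_r\psi=rU_1$ and $\partial_1\psi=-rU_r$, and hence
\begin{equation}\label{curl}
\curl\Psi=U,\qquad \Div\Psi=0,\qquad \nabla\psi=\sigma\times U .
\end{equation}
In general we mollify $U$ with a radial kernel, which preserves invariance and solenoidality. By \eqref{mink} we may pass to the limit, so that \eqref{curl} holds in the sense of distributions in $B_4$. It follows that $-\Delta\Psi=\curl U$. The interior estimate for the Laplacian, along with \eqref{basic} and \eqref{mink}, proves the bound in \eqref{pot1}.

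In particular $\psi$ is continuous, and it vanishes on the axis. By \eqref{curl}, $\nabla\psi=0$ in the interior of $\B$, which is connected. Since $\B$ meets the axis, $\psi=0$ in $\B$. Therefore $\Psi=0$ in $\B$ off the axis and, by continuity, in all of $\B$. Finally, \eqref{pot2} follows from $|\Psi|^2=\psi^2/r^2$ and $U\cdot\nabla\psi=0$.
\end{proof}

The next lemma says that the set where a function is small carries little of its gradient. It is an instance of the truncation method for elliptic equations with $L^1$ data \cite{BG}.

\begin{lemma}\label{le:trunc}
Let $f\in W^{2,2}(B_3)$ and $\eta>0$. Then, for $q=2$ and $q=4$,
\[
\int_{B_2\cap\{|f|<\eta\}}|\nabla f|^q\le C\,\eta\,\|f\|_{W^{2,2}(B_3)}^{q-1}.
\]
\end{lemma}

\begin{proof}
Fix $\mu\in C_0^\infty(B_3)$ with $\mu\ge0$ and $\mu=1$ in $B_2$. Put
\[
X:=\mu\,|\nabla f|^{q-2}\nabla f,\qquad f_\eta:=\max\{-\eta,\min\{f,\eta\}\}.
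\]
By the Sobolev embedding, $f_\eta\in W^{1,6}(B_3)$ and $X\in W_0^{1,6/5}(B_3)$, with $\|\Div X\|_{1,B_3}\le C\|f\|_{W^{2,2}(B_3)}^{q-1}$. The integral to be estimated does not exceed
\[
\int_{B_3}\nabla f_\eta\cdot X=-\int_{B_3}f_\eta\Div X\le\eta\,\|\Div X\|_{1,B_3}.\qedhere
\]
\end{proof}

Let $S_\eta:=\{x\in B_2:|\Psi(x)|<\eta\}$. On this set every Cartesian component of $\Psi$ is less than $\eta$ in modulus. Applying Lemma \ref{le:trunc} to each component and using \eqref{pot1}, we find
\begin{equation}\label{layer}
\int_{S_\eta}|U|^2\le C\int_{S_\eta}|\nabla\Psi|^2\le C\eta A,\qquad
\int_{S_\eta}|\nabla\Psi|^4\le C\eta A^3 .
\end{equation}
No information on the geometry of $S_\eta$ is needed. In particular, $S_\eta$ may contain stagnant regions and any number of separating streamlines.

We can now construct the test field.

\begin{lemma}\label{le:test}
For every $\eta\in(0,A]$ there is an invariant solenoidal field $a\in W^{1,2}(\R^3)$, supported in $B_2$ and equal to $e_1$ near $\B$, such that
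\begin{equation}\label{test}
\|\nabla a\|_2\le C\,A^{3/2}\eta^{-3/2},\qquad
\Big|\int U\otimes U:\nabla a\Big|\le C\,A^{3/2}\eta^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\chi\in C^\infty(\R)$ with $\chi(s)=1$ for $s\le\frac14$ and $\chi(s)=0$ for $s\ge\frac12$. Set
\[
\phi:=\zeta\,\chi\big(|\Psi|^2/\eta^2\big),\qquad
a:=\tfrac12\curl(\phi\,\sigma)=\phi\,e_1+\tfrac12\nabla\phi\times\sigma .
\]
The function $\phi$ belongs to $W^{2,2}(\R^3)$, does not depend on $\theta$, and has compact support in $S_\eta$. Since $\Psi$ is continuous and vanishes in $\B$, we have $\phi=1$ near $\B$. Hence $a$ is invariant, solenoidal, and equal to $e_1$ near $\B$. By the chain rule, in $S_\eta$ we have
\[
|\nabla a|\le C\big(|\nabla\phi|+|\nabla^2\phi|\big)
\le C\Big(1+\frac{|\nabla^2\Psi|}{\eta}+\frac{|\nabla\Psi|^2}{\eta^2}\Big).
\]
From \eqref{pot1} and \eqref{layer} we then get
\[
\|\nabla a\|_2\le C\big(1+A\eta^{-1}+A^{3/2}\eta^{-3/2}\big),
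\]
which proves the first inequality in \eqref{test} because $\eta\le A$.

To prove the second, let $\omega:=\curl U$ and write $U\cdot\nabla U=\frac12\nabla|U|^2-U\times\omega$. The gradient term is in $L^{3/2}(B_2)$, and it is orthogonal to the compactly supported solenoidal field $a\in L^6$. Thus
\begin{equation}\label{lamb}
\int U\otimes U:\nabla a=\int(U\times\omega)\cdot a .
\end{equation}
Since $U\cdot\sigma=0$, we have
\begin{align*}
(U\times\omega)\cdot(\nabla\phi\times\sigma)
&=(U\cdot\nabla\phi)(\omega\cdot\sigma)-(U\cdot\sigma)(\omega\cdot\nabla\phi)\\
&=(U\cdot\nabla\phi)(\omega\cdot\sigma).
\end{align*}
So only the derivative of $\phi$ along the streamlines enters \eqref{lamb}. By \eqref{pot2}, with $s:=|\Psi|^2/\eta^2$,
\[
U\cdot\nabla\phi=\chi(s)\,U\cdot\nabla\zeta-2\,\zeta\,s\,\chi'(s)\,\frac{U_r}{r}.
\]
This expression contains no negative power of $\eta$, and it gives $r\,|U\cdot\nabla\phi|\le C|U|$. Recalling that $|\sigma|=r$, we conclude that
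\[
|(U\times\omega)\cdot a|\le C\,|\omega|\,|U|\quad\text{in }S_\eta,
\]
while $a=0$ outside $S_\eta$. By \eqref{basic} and \eqref{layer}, the modulus of \eqref{lamb} is then at most $C\|\omega\|_2\|U\|_{2,S_\eta}\le CA(\eta A)^{1/2}$.
\end{proof}

\begin{lemma}\label{le:force}
Every Leray solution satisfies
\begin{equation}\label{force}
|F|\le C\,A^{3/2}\,(A+W^2)^{1/4},\qquad |T|\le C\,(1+W)\,A .
\end{equation}
\end{lemma}

\begin{proof}
We use the field of Lemma \ref{le:test} in \eqref{drag} and \eqref{split}. The last two integrals in \eqref{split} are bounded by $(V+W^2)\|\nabla a\|_2$. Hence, for $0<\eta\le A$,
\[
|F|\le C\,A^{3/2}\big(\eta^{1/2}+(A+W^2)\,\eta^{-3/2}\big).
\]
Choose $\eta:=\min\{A,(A+W^2)^{1/2}\}$. Since $A\ge1$ and $W\le CA$, we have $\eta\le(A+W^2)^{1/2}\le C\eta$, and the first inequality follows.

As for the torque, $\nabla\sigma$ is skew-symmetric and $U\cdot\sigma=0$, so that
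\[
u\otimes u:\nabla b_2=(w\cdot\sigma)(u\cdot\nabla\zeta).
\]
Therefore $|T|\le C(W\|u\|_{2,B_2}+V)$, and \eqref{basic} completes the proof.
\end{proof}

\section{Polynomial Bounds for Dissipation and Drag}
We first state the estimate that holds without any symmetry of the flow.

\begin{theorem}\label{th:gen}
There is a numerical constant $C$ with the following property. For every body $\B$ as in Section 1, all $\lambda>0$ and $\varpi\in\R$, and every Leray solution $u$ of \eqref{NS},
\begin{equation}\label{gen}
\|\nabla u\|_2\le C\Big[(1+\lambda)^4+|\varpi|+(\lambda^2+|\varpi|)\,\|u-\Pi u\|_{4,B_2}\Big].
\end{equation}
In particular, if $\varpi=0$ and $\lambda\ge1$, then
\begin{equation}\label{genF}
F\le C\big(\lambda^7+\lambda^3\,\|u-\Pi u\|_{4,B_2}^2\big).
\end{equation}
\end{theorem}

\begin{proof}
We may assume $V\ge1+\lambda$, so that $A\le2V$. Lemmas \ref{le:energy} and \ref{le:force} give
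\[
V^2\le C\lambda\,V^{3/2}(V+W^2)^{1/4}+C|\varpi|(1+W)\,V .
\]
One of the two terms on the right is at least $V^2/2$. If it is the second, then $V\le C|\varpi|(1+W)$. If it is the first, then $V^2\le C\lambda^4(V+W^2)$, whence $V\le C(\lambda^4+\lambda^2W)$. This proves \eqref{gen}. If $\varpi=0$, then $F=V^2/\lambda$ by Lemma \ref{le:energy}, and \eqref{genF} follows.
\end{proof}

For axisymmetric flow the right-hand side of \eqref{gen} can be expressed in terms of the data alone. This is our main result.

\begin{theorem}\label{th:axi}
There is a numerical constant $C$ such that, for every body $\B$ as in Section 1, all $\lambda>0$ and $\varpi\in\R$, and every axisymmetric Leray solution $u$ of \eqref{NS},
\begin{equation}\label{axi}
\|\nabla u\|_2\le CM,\qquad |F|\le C(1+|\varpi|)^{1/4}M^{7/4},\qquad |T|\le C(1+|\varpi|)^{1/2}M^{3/2},
\end{equation}
where
\[
M:=(1+\lambda)^4(1+|\varpi|)+|\varpi|^3 .
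\]
In particular, if the body does not spin and $\lambda\ge1$, then
\[
\|\nabla u\|_2\le C\lambda^4,\qquad F\le C\lambda^7,
\]
and the drag coefficient does not exceed $C\lambda^5$.
\end{theorem}

\begin{proof}
By Lemma \ref{le:swirl}, $W\le|\varpi|^{1/2}V^{1/2}$. Inserting this into \eqref{gen} and using Young's inequality, we get
\[
V\le C\big[(1+\lambda)^4+|\varpi|+(\lambda^2+|\varpi|)^2|\varpi|\big]+\tfrac12V,
\]
so that $V\le CM$. Consequently $A\le CM$ and $W^2\le C|\varpi|M$. The remaining bounds in \eqref{axi} now follow from \eqref{force}.
\end{proof}

We give two consequences. The first is a maximum modulus estimate.

\begin{corollary}
Suppose, in addition, that $\Omega$ is of class $C^2$. Then every axisymmetric Leray solution with $\varpi=0$ and $\lambda\ge1$ satisfies
\[
\|u\|_\infty\le C_\Omega\,\lambda^8,
\]
where $C_\Omega$ depends only on $\Omega$.
\end{corollary}

\begin{proof}
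In this proof constants may depend on $\Omega$. Cover $\overline\Omega$ by balls of a fixed small radius, each of them either well inside $\Omega$ or centered on $\partial\Omega$. All norms below are taken on the intersection of $\Omega$ with a concentric enlargement of one of these balls, which we shrink at each step.

We have $\|u\|_{W^{1,2}}\le CA$. From $\nabla p=\Delta u-\Div(u\otimes u)$ it follows that $\|p-\bar p\|_2\le CA^2$ for a suitable constant $\bar p$. We now use the interior and boundary $W^{2,q}$ estimates for the Stokes system \cite[Sections IV.4 and IV.5]{Ga}. These bound $\|u\|_{W^{2,q}}$ on a smaller set by $C(\|u\cdot\nabla u\|_q+\|u\|_{W^{1,q}}+\|p-\bar p\|_q)$.

For $q=3/2$ they give $\|u\|_{W^{2,3/2}}\le CA^2$, and so $\|\nabla u\|_3\le CA^2$. Then $\|u\cdot\nabla u\|_2\le CA^3$, and for $q=2$ they give $\|u\|_{W^{2,2}}\le CA^3$. By Agmon's inequality,
\[
\|u\|_\infty\le C\|u\|_{W^{1,2}}^{1/2}\|u\|_{W^{2,2}}^{1/2}\le CA^2 .
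\]
Since $A\le C\lambda^4$ by Theorem \ref{th:axi}, the proof is complete.
\end{proof}

The second consequence concerns a homogeneous sphere of radius $L$ and density $\rho_s>\rho$ that falls steadily, without spin, under the gravity $g$. Let
\[
{\rm Ga}:=\big((\rho_s/\rho-1)\,gL^3\big)^{1/2}/\nu
\]
be the Galilei number. Axisymmetric steady falls exist for every ${\rm Ga}>0$; see \cite[Section 4]{Gah}. In the frame of the sphere they solve \eqref{NS} with $\varpi=0$, where $\lambda>0$ is the unknown terminal speed. The balance of forces reads $F=\frac43\pi\,{\rm Ga}^2$. Since $F\le C(1+\lambda)^7$ by \eqref{axi}, we obtain the following.

\begin{corollary}
There is a numerical constant $c>0$ such that the terminal speed of every axisymmetric steady fall of a sphere satisfies
\[
1+\lambda\ge c\,{\rm Ga}^{2/7}.
\]
\end{corollary}

The exponential estimate would give only a lower bound of order $\log{\rm Ga}$. We close with two remarks.

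\begin{remark}
The assumptions that $\B$ be connected and meet the axis serve to make the constants independent of the shape. If constants are allowed to depend on $\B$, both theorems hold for any finite union of disjoint Lipschitz bodies of revolution $\B_j$ with connected exterior, rings included.

Indeed, the proof of Lemma \ref{le:pot} shows that $\psi$ equals a constant $\psi_j$ in $\B_j$, with $|\psi_j|\le CA$, and that $\psi_j=0$ if $\B_j$ meets the axis. Take cut-off functions $\zeta_j$ independent of $\theta$, with disjoint supports, such that $\zeta_j=1$ near $\B_j$ and the support of $\zeta_j$ avoids the axis whenever $\B_j$ does. Near this support the field $\Psi_j:=\Psi-\psi_j\sigma/r^2$ satisfies \eqref{pot1}, with $\B_j$ in place of $\B$, as well as \eqref{pot2}. The proof of Lemma \ref{le:test} then applies with
\[
\phi:=\sum_j\zeta_j\,\chi\big(|\Psi_j|^2/\eta^2\big),
\]
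and the rest is unchanged.
\end{remark}

\begin{remark}
For $\varpi=0$ and $\lambda\ge1$, Theorem \ref{th:gen} gives an alternative for flows without symmetry: either $\|\nabla u\|_2\le C\lambda^4$, or
\[
\|u-\Pi u\|_{4,B_2}\ge C^{-1}\lambda^{-2}\|\nabla u\|_2 .
\]
Thus, along any family of solutions whose drag grows faster than every power of $\lambda$, the deviation from symmetry near the body must grow faster than every power as well. Whether such a family exists remains open.
\end{remark}

\end{document}
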